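\documentclass{amsart}
\usepackage{mathrsfs,amsmath,amsthm,amssymb}

\newtheorem{thm}{\textsc{Theorem}}[section]
\newtheorem{lem}[thm]{\textsc{Lemma}}
\newtheorem{cor}[thm]{\textsc{Corollary}}
\newtheorem{pro}[thm]{\textsc{Proposition}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\textsc{Definition}}
\newtheorem{rem}{\textsc{Remark}}
\newenvironment{pf}{\par\noindent\textbf{Proof:}}{\qed\par\medskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\qq}{\overline{\QQ}}
\newcommand{\cc}[1]{\mathscr{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The rank of the fibres of generic rational elliptic surfaces]{A bound for the rank of the fibres of generic rational elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

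\begin{abstract}
We study how far the Mordell--Weil rank of a rational elliptic surface can be raised by base change and by specialization. For a very general such surface, we prove that the rank after a base change of genus $g$ is bounded in terms of $g$ alone, whatever the degree of the covering. We also prove that, over every finitely generated field of definition, the ranks of all its rational fibres are bounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field finitely generated over $\QQ$ and $\pi:\cc{E}\rightarrow\PP^1$ a relatively minimal, geometrically rational elliptic surface over $K$ with a section. Write $r$ for the rank of the generic fibre and $r_t$ for that of a smooth fibre $E_t$, $t\in\PP^1(K)$. For a covering $C\rightarrow\PP^1$, put $\cc{E}_C=\cc{E}\times_{\PP^1}C$.

The geometric way of finding fibres with $r_t>r$ goes back to N\'eron \cite{N}. One looks for a curve $C$ of genus zero or one over which $\cc{E}$ acquires new sections, and then specializes. Over number fields, Salgado \cite{Sa} obtained in this way infinitely many fibres with $r_t\geq r+2$ on a large class of surfaces. Loughran and Salgado \cite{LS} showed that such fibres form a non-thin set for many surfaces with a conic bundle. Dias Costa and Salgado \cite{DS} reached $r+3$ on certain surfaces with a non-reduced fibre.

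These results leave open whether the process ever stops:
\begin{itemize}
\item[1)] Is the rank of $\cc{E}_C$ bounded when $C$ runs over all coverings of genus zero or one?
\item[2)] Is $r_t$ bounded when $t$ runs over $\PP^1(K)$?
\end{itemize}
The Shioda--Tate formula only gives a bound for 1) that is linear in the degree of the covering. In genus zero the question is a case of the open problem of the boundedness of ranks over $\CC(t)$, where the largest published value known to us is 76 \cite{R76}. Over $\mathbb{F}_p(t)$ ranks are unbounded \cite{U1}.

We answer both questions for the generic surface. Suppose that $\cc{E}$ has twelve distinct geometric singular fibres. Let $R$ be the field generated over $\QQ$ by the cross-ratios of the twelve points below them, and let $\mu(\cc{E})$ be its transcendence degree. The moduli space has dimension eight, so $\mu(\cc{E})\leq 8$. Equality holds, for instance, for the pencil of plane cubics through eight points with algebraically independent coordinates.

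\begin{thm}\label{thA}
For every $g\geq0$ there is a constant $c(g)$ with the following property. Let $\cc{E}$ be a complex rational elliptic surface with twelve singular fibres and $\mu(\cc{E})\geq 7$. For every smooth projective connected curve $C$ of genus $g$ and every non-constant morphism $C\rightarrow\PP^1$,
\[\rank\cc{E}_C(\CC(C))\leq c(g).\]
\end{thm}

Among the surfaces with twelve singular fibres, the hypothesis excludes only a countable union of subvarieties of codimension at least two. In particular there is an absolute limit to any base change construction that, like those of \cite{Sa}, works uniformly in a family dominating the moduli space.

\begin{cor}\label{corA}
Consider a family of rational elliptic surfaces over an irreducible $\qq$-variety which dominates the moduli space, together with a family of coverings of $\PP^1$ of genus at most one. The base-changed family has at most $\max(c(0),c(1))$ generically independent sections.
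\end{cor}

The next theorem answers question 2). It concerns all rational fibres, including those that do not come from a curve of genus at most one.

\begin{thm}\label{thB}
Let $K$ be a finitely generated extension of $\QQ$ and $\cc{E}$ a rational elliptic surface over $K$ with twelve singular fibres and $\mu(\cc{E})=8$. Then
\[\sup\{r_t;\ t\in\PP^1(K),\ E_t\text{ smooth}\}<\infty.\]
\end{thm}

The closest earlier result is due to Ulmer \cite{U2}. Following an idea of Voisin \cite{V}, he differentiates in the direction of the moduli and proves that a very general elliptic surface with $p_g\geq2$ acquires no section under any rational base change. As he points out, this is false for rational surfaces. They have no holomorphic $2$-forms, they are covered by rational multisections, and their rank does grow. In another direction, the rank of any non-isotrivial complex elliptic surface over $\PP^1$ has recently been shown to be bounded in Kummer towers, and in rational towers whose Galois closures have bounded genus \cite{Ab}. For Galois coverings see also \cite{P}. Theorem \ref{thA} makes no assumption on the monodromy or the ramification of the covering.

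\begin{rem}
The proof is by contradiction and gives no value for $c(g)$. It relies on the derivations of the ground field, so it says nothing about an individual surface over a number field. There both questions remain open.
\end{rem}

We also differentiate along the moduli, but to all orders. Suppose that the rank is unbounded, and let $n$ be the degree of the covering $t:C\rightarrow\PP^1$. A degree count, in the manner of generalized Wronskians, shows that the elliptic logarithms of the sections satisfy a system of linear partial differential equations with finitely many characteristic directions, all of height $o(n)$. A finer count shows that the conormal directions of most singular fibres are characteristic. This forces $t$ to satisfy a Riccati system with coefficients of height $o(n)$, and a last degree count rules out that case. The operators we use extend Manin's homomorphism \cite{M}.

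Sections 2 and 3 collect the geometric and the arithmetic tools. Section 2 also states Theorem \ref{thC}, a common source for the results above. It is proved in Section 4, and Section 5 deduces Theorems \ref{thA} and \ref{thB} from it.

\section{Geometric preliminaries}

\subsection{Weierstrass models}\label{models}

We write a rational elliptic surface as
\[y^2=x^3+A(T)x+B(T),\qquad \deg A\leq4,\quad\deg B\leq6,\]
and put $\Delta=4A^3+27B^2$ and $J=6912A^3/\Delta$. If $\Delta$ has twelve distinct roots $b_1,\dots,b_{12}$, then $A$ and $B$ are coprime as binary forms of degrees 4 and 6. In that case $J$ has degree twelve, with simple poles at the $b_i$.

\begin{lem}\label{normal}
Over an algebraically closed field of characteristic zero, a rational elliptic surface with twelve singular fibres has an equation as above with $\deg\Delta=12$ and with coefficients algebraic over $R$.
\end{lem}

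\begin{pf}
Choose $T$ so that all the $b_i$ are finite and three of them are rational numbers. Then $b_i\in R$. Scale $x$ and $y$ to make $\Delta$ monic. A derivation $\xi$ vanishing on $R$ kills the coefficients of $\Delta$, so $12A^2A^\xi=-54BB^\xi$, where $\xi$ acts on coefficients. The form $A^2$ of degree eight then divides $B^\xi$. Hence $B^\xi=A^\xi=0$.
\end{pf}

If $F=k(C)$ is the function field of a smooth projective curve over an algebraically closed field, the \emph{height} $h(f)$ of $f\in F$ is the degree of its polar divisor.

\begin{dfn}\label{datum}
A \emph{datum of size} $\kappa$ consists of an algebraically closed field $k\supset\QQ$, a function field $F=k(C)$ of genus at most $\kappa$, polynomials $A,B\in F[T]$ as above with coefficients of height at most $\kappa$, and an element $t\in F$, such that:
\begin{itemize}
\item[i)] $\Delta$ has twelve distinct roots $b_i\in F$, all different from $t$, and the coefficients of $A$ and $B$ are algebraic over the field $R$ generated by their cross-ratios;
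\item[ii)] $F$ is algebraic over $R(t)$ and has transcendence degree $q\in\{8,9\}$ over $\QQ$;
\item[iii)] the curve $E:y^2=x^3+A(t)x+B(t)$ has invariant $j=J(t)\notin k$.
\end{itemize}
\end{dfn}

\begin{thm}\label{thC}
For a datum of size $\kappa$, the rank of $E(F)$ is bounded in terms of $\kappa$.
\end{thm}

For the rest of this section fix a datum and put $n=h(t)$. At a place $v$ of $C$, let $\varpi$ be a uniformizer and write $dx/y=\ell\,\omega_0$, where $\omega_0$ is the differential of a minimal model. The elements $\ell$ generate an invertible subsheaf $\cc{L}\subset F$. We put $\chi=-\deg\cc{L}$.

The minimal model has coefficients $\ell^4A(t)$ and $\ell^6B(t)$. Since the resultant of $A$ and $B$ is non-zero, there is an effective divisor $S$, of degree bounded in terms of $\kappa$, such that
\begin{equation}\label{ell}
|\ord_v\ell-\max(0,-\ord_vt)|\leq\ord_vS\qquad\text{for all }v.
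\end{equation}
Thus $\chi=n+O(1)$. Enlarging $S$, we may suppose that outside $S$ the $b_i$ are integral with distinct reductions, $E$ is semistable, and its multiplicative places are the zeros of the functions $t-b_i$. There are at most $12n+O(1)$ of these.

\subsection{Differential operators}\label{operators}

Let $\cc{T}$ be the sheaf of all derivations of $\cc{O}_C$ into itself, not necessarily $k$-linear. It is a vector bundle of rank $q$, an extension of a trivial bundle by the tangent bundle of $C$.

Choose $s_0\in F\setminus k$ of height at most $\kappa+1$ and a transcendence basis $s_1,\dots,s_{q-1}$ of $k$. Put $\partial_a=\partial/\partial s_a$. The forms $ds_a$ have poles bounded by twice the polar divisor of $s_0$, and $\det\cc{T}^\vee$ is the canonical bundle. So there is an effective divisor $\Theta$ with
\begin{equation}\label{theta}
\deg\Theta=O(g(C)+h(s_0))
\end{equation}
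such that the $\partial_a$ are sections of $\cc{T}(\Theta)$ and form a basis of $\cc{T}$ outside $\Theta$. For $v\notin\Theta$, the \emph{conormal} at $v$ is the reduction of $(\partial_0\varpi:\dots:\partial_{q-1}\varpi)$. Its first coordinate is non-zero, since $\partial_0$ generates the tangent bundle at $v$.

Let $D=F[\partial_0,\dots,\partial_{q-1}]$, with its filtration $D_m$ by order. Let $\cc{D}_m\subset D_m$ be the $\cc{O}_C$-module spanned by the products of at most $m$ sections of $\cc{T}$. If $\cc{A}\subset F$ is an invertible sheaf with local generator $f$, put $\cc{D}_m(\cc{A})=f\cc{D}_mf^{-1}$. These operators preserve $\cc{A}$, and
\[\cc{D}_m(\cc{A})/\cc{D}_{m-1}(\cc{A})=\mathrm{Sym}^m\cc{T}\supset\mathrm{Sym}^m(\cc{O}_C^{q})(-m\Theta).\]
Hence every quotient of $\mathrm{Sym}^m\cc{T}$ or of $\cc{D}_m(\cc{A})$ has degree at least $-O_m(\deg\Theta)$, independently of $\cc{A}$.

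\subsection{The Gauss--Manin connection}

The de Rham cohomology of an elliptic curve $y^2=x^3+ax+b$ has basis $dx/y,\ x\,dx/y$. All derivations of the ground field act on it through the Gauss--Manin connection, which is integrable. Put $\delta=4a^3+27b^2$ and $\theta=3b\,da-2a\,db$. By the classical formulas, the diagonal entries of the connection matrix are rational multiples of $d\delta/\delta$. The other two entries are non-zero rational multiples of $\theta/\delta$ and $a\theta/\delta$. Moreover $dj/j=27b\theta/(a\delta)$.

\begin{lem}\label{local}
Let $\cc{O}\supset\QQ$ be a discrete valuation ring with uniformizer $\varpi$ and with a derivation $\partial$ such that $\partial\varpi=1$. Consider a minimal Weierstrass equation over $\cc{O}$, and let $\Lambda_0$ be the lattice spanned by $\omega_0=dx/y$ and $x\,dx/y$. Let $\xi$ be any derivation of $\cc{O}$.
\begin{itemize}
\item[i)] We have $\xi\Lambda_0\subset\varpi^{-10}\Lambda_0$. If the reduction is good, then $\xi\Lambda_0\subset\Lambda_0$.
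\item[ii)] Suppose that the reduction is multiplicative, and put $\Lambda_m=\Lambda_0+\sum_{i\leq m}\cc{O}\,\partial^i\omega_0$. For every $m\geq 0$ the module $\Lambda_{m+1}/\Lambda_m$ has length one, $\xi\Lambda_m\subset\Lambda_{m+1}$, and
\[\xi\partial^m\omega_0\equiv\xi(\varpi)\,\partial^{m+1}\omega_0\pmod{\Lambda_m}.\]
If $\xi(\varpi)\in\varpi\cc{O}$, then $\xi\Lambda_m\subset\Lambda_m$.
\end{itemize}
\end{lem}

\begin{pf}
In the case of potentially good reduction, $\ord\delta\leq10$. In the other cases the formula for $dj/j$ shows that $\theta/\delta$ has at most a double pole. This gives i).

In ii), $a$ and $b$ are units. So the connection is logarithmic and its residue does not kill $\omega_0$. As always for semistable reduction, the residue is nilpotent. Thus $\omega_0$ and $w=\varpi\partial\omega_0$ form a basis of $\Lambda_0$, and $\partial w\in\Lambda_0$. It follows that $\partial\Lambda_m\subset\Lambda_{m+1}$ and that $\Lambda_1/\Lambda_0$ has length one. For $m\geq1$ we have
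\[\varpi\partial^{m+1}\omega_0=\partial^mw-m\partial^m\omega_0\equiv-m\partial^m\omega_0\pmod{\Lambda_{m-1}}.\]
Hence $\varpi$ kills $\Lambda_{m+1}/\Lambda_m$. The same congruence shows that $\Lambda_{m+1}=\Lambda_m$ would imply $\Lambda_m=\Lambda_{m-1}$. So all the lengths are one.

Finally write $\xi=\xi(\varpi)\partial+\xi'$ with $\xi'(\varpi)=0$. The derivations killing $\varpi$ preserve $\Lambda_0$ and are stable under bracket with $\partial$. By induction they preserve every $\Lambda_m$. The remaining assertions follow.
\end{pf}

Let $V=H^1_{dR}(E/F)$ and let $\omega\in V$ be the class of $dx/y$. The lattices $\Lambda_0$ at the places of $C$ form a vector bundle of degree zero, because $dx/y\wedge x\,dx/y$ does not depend on the model. The lattices $\ell\Lambda_0$ therefore form a bundle of degree $-2\chi\leq0$. Note that locally $\cc{D}_m(\cc{L})\omega=\ell\,\cc{D}_m\omega_0$.

\subsection{Elliptic logarithms}

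From now on $r$ denotes the rank of $E(F)$. Choose independent points $p_1,\dots,p_r$. The de Rham cohomology $H$ of $E$ relative to $\{O,p_1,\dots,p_r\}$ fits in an exact sequence of $D$-modules
\[0\rightarrow F^r\rightarrow H\rightarrow V\rightarrow0,\]
where $D$ acts on $F^r$ coordinatewise. The regular form $dx/y$ defines an element $Z\in H$ above $\omega$. In analytic terms, $Z$ is the vector formed by the two periods of $dx/y$ and the logarithms $z_i=\int_O^{p_i}dx/y$. If $P\in D$ kills $\omega$, then $PZ=(Pz_1,\dots,Pz_r)\in F^r$.

\begin{lem}\label{wronskian}
If a local section $P$ of $\cc{D}_m(\cc{L})$ kills $\omega$, then $PZ$ is a local section of $\cc{L}^{\oplus r}$. Consequently, if $\cc{N}\subset\cc{D}_m(\cc{L})Z$ is a coherent subsheaf with image $\cc{U}$ in $V$, then
\[\chi\cdot(\rank\cc{N}-2)\leq\deg\cc{U}-\deg\cc{N}.\]
\end{lem}

\begin{pf}
Fix a place $v$ and an embedding $k\subset\CC$. The elements of $\cc{O}_v$ become germs of holomorphic functions of $(\varpi,s_1,\dots,s_{q-1})$, and those of $\cc{T}_v$ become holomorphic vector fields.

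A positive multiple $Np_i$ is a section of the smooth locus of the minimal Weierstrass model. This locus is a family of connected commutative Lie groups, so the section has a holomorphic logarithm $\zeta_i$ with respect to $\omega_0$. Then $Nz_i$ and $\ell\zeta_i$ differ by a period, which is killed by $P$. Hence $N\ell^{-1}Pz_i=(\ell^{-1}P\ell)\zeta_i$ is holomorphic, which is the first assertion.

The kernel of $\cc{N}\rightarrow\cc{U}$ is thus a subsheaf of $\cc{L}^{\oplus r}$ of rank at least $\rank\cc{N}-2$. Its degree is at most $-\chi$ times its rank.
\end{pf}

The next lemma is a form of Manin's theorem of the kernel \cite{M}.

\begin{lem}\label{manin}
Let $\xi$ be a derivation of $F$ with $\xi(j)\neq0$. If an $F$-subspace $N\subset H$ contains $D_2Z$ and is stable under $\xi$, then $\dim N\geq r$.
\end{lem}

\begin{pf}
We show that $N\supset F^r$. Let $F_0=\ker\xi$, a field algebraically closed in $F$ which does not contain $j$. The subspace $N\cap F^r$ is stable under $\xi$, so its reduced echelon basis has entries in $F_0$. If it is a proper subspace, it is therefore orthogonal to some non-zero $(c_1,\dots,c_r)\in F_0^r$.

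Choose a field $F_1\supset F_0$, algebraically closed in $F$, such that $j$ is a transcendence basis of $F/F_1$. Let $L\in D_2$ be the Picard--Fuchs operator of $\omega$ for the $F_1$-derivation $d/dj$. Since $LZ\in N\cap F^r$, we have $\sum c_iLz_i=0$.

After embedding $F_1$ in $\CC$, we may regard $E$ as a non-isotrivial elliptic curve over the function field of a complex curve. Then $\sum c_iz_i$ is a complex linear combination of the periods. In other words, $dx/y$ has identically zero integral over a class $\gamma\in H_1(E,\{O,p_1,\dots,p_r\};\CC)$ with boundary $\sum c_i([p_i]-[O])$. The two periods are linearly independent functions, so $\gamma$ is the only class with these properties. Hence it is invariant under monodromy.

The invariant classes form a subspace defined over $\QQ$. So there is an integral invariant class with boundary $\sum c_i'([p_i]-[O])\neq0$. The point $\sum c_i'p_i$ then has a single-valued logarithm, and so is divisible by every integer in the Mordell--Weil group. By the Lang--N\'eron theorem it is zero. This contradicts the independence of the $p_i$.
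\end{pf}

\section{Arithmetic preliminaries}

\subsection{Heights along a sequence}\label{heights}

The height of a point $(f_0:\dots:f_s)$ over $F$ is $-\sum_v\min_i\ord_vf_i$. It extends to $\overline F$ on dividing by the degree of a field of definition. We use the following standard facts.
\begin{itemize}
\item[a)] Sums, products, quotients and roots of polynomials of bounded degree have height bounded linearly in the heights of the data. Also $h(\partial_af)\leq2h(f)+\deg\Theta$ for $f\in F$.
\item[b)] If $U_0,\dots,U_s\in F[T]$ have no common factor, maximal degree $d$ and coefficients of height at most $\nu$, then $h(U_0(t):\dots:U_s(t))=dn+O_{d,s}(\nu)$.
\end{itemize}

Suppose that Theorem \ref{thC} is false. Then there is a sequence of data, with the same $\kappa$ and the same $q$, for which $r\rightarrow\infty$. The Shioda--Tate formula and the Lefschetz bound give $r\leq10\chi+2\kappa$, so $n\rightarrow\infty$. \emph{We fix such a sequence until the end of Section 4} and omit its index.

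To avoid repeated passage to subsequences, we fix a non-principal ultrafilter. (Heights are used in a similar way in \cite{RR}.) Statements are meant to hold on a set of indices belonging to the ultrafilter, and limits and the symbols $O$ and $o$ are taken along it. The integers $l$ and $m$ below never depend on the index. Implied constants may depend on them, but the constants called $c$ and $c'$ do not.

Let $\FF$ be the ultraproduct of the fields $F$, and let $\DD=\FF[\partial_0,\dots,\partial_{q-1}]$, filtered by the order as $\DD=\bigcup\DD_m$. A finite extension of $\FF$ is an ultraproduct of extensions of the same degree. An element or a projective point is called \emph{small} if its height is $o(n)$. The small elements of $\FF$ form a field $\KK$, stable under the $\partial_a$, which contains the $b_i$ and the coefficients of $A$ and $B$. By a), $t$ is transcendental over $\KK$. A non-zero small element has $o(n)$ zeros and poles. A derivation $\sum\xi_a\partial_a$ is called small if all $\xi_a\in\KK$.

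\subsection{Characteristic points}

Let $w$ belong to the ultraproduct of the modules $H$. The principal symbols of the operators in $\DD$ that kill $w$ span a homogeneous ideal $I(w)\subset\FF[X_0,\dots,X_{q-1}]$, and
\[(\FF[X]/I(w))_m=\DD_mw/\DD_{m-1}w.\]
Let $\Gamma(w)\subset\PP^{q-1}(\overline\FF)$ be its zero set. We say that $w$ has \emph{linear growth} if $\dim\DD_mw$ is unbounded and at most $c(m+1)$. In that case the Hilbert polynomial is a positive constant, so $\Gamma(w)$ is finite and non-empty.

We identify a derivation $\xi=\sum\xi_a\partial_a$ with its symbol $\sum\xi_aX_a$. We write $\alpha(\xi)=0$ when this form vanishes at the point $\alpha$.

\begin{lem}\label{slope}
Suppose that $w$ has linear growth, and let $N$ be the largest height of a point of $\Gamma(w)$. There is a constant $c$ such that, for every $m$ and every sequence of invertible sheaves $\cc{A}\subset F$,
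\[\deg\cc{D}_m(\cc{A})w\geq(m^2/2-cm)N-O(1).\]
\end{lem}

\begin{pf}
Let $\cc{Q}_l$ be the quotient of $\cc{D}_l(\cc{A})w/\cc{D}_{l-1}(\cc{A})w$ by its torsion. The degree to be estimated is at least $\sum_{l=1}^m\deg\cc{Q}_l$. There is a generically surjective map
\[\mathrm{Sym}^l(\cc{O}_C^q)(-l\Theta)\rightarrow\cc{Q}_l,\]
whose generic kernel is $I(w)_l$. So every quotient of $\cc{Q}_l$ has degree at least $-O(1)$. These statements survive pull-back to a covering of bounded degree, with degrees normalized accordingly. We may thus assume that the points of $\Gamma(w)$ are rational.

The ideal $\mathfrak p_\beta$ of a point $\beta\in\Gamma(w)$ is generated by the linear forms $\beta_aX_b-\beta_bX_a$, which have height at most $N$. Let $\alpha\in\Gamma(w)$ have height $N$. The localization of $\FF[X]/I(w)$ at $\mathfrak p_\alpha$ is Artinian. Take a product of these generators of $\mathfrak p_\alpha$ that is non-zero there and has maximal length. Multiply it by a high power of a coordinate not vanishing at $\alpha$. For each $\beta\neq\alpha$, multiply it also by a high power of a generator of $\mathfrak p_\beta$ not vanishing at $\alpha$.

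We obtain a form $\sigma$, of some degree $l_0$, whose annihilator in $\FF[X]/I(w)$ is exactly $\mathfrak p_\alpha$. It spans a line subbundle $\cc{S}\subset\mathrm{Sym}^{l_0}(\cc{O}_C^q)$ of degree at least $-l_0N$. Let $\cc{O}_C^q\rightarrow\cc{B}$ be the line bundle quotient defined by $\alpha$, so that $\deg\cc{B}=N$. For $l\geq l_0$, the image of $\cc{S}\otimes\mathrm{Sym}^{l-l_0}(\cc{O}_C^q)(-l\Theta)$ in $\cc{Q}_l$ is $\cc{S}\otimes\cc{B}^{\otimes(l-l_0)}(-l\Theta)$. Therefore
\[\deg\cc{Q}_l\geq(l-2l_0)N-O(1).\]
This also holds for $l<l_0$, and we sum over $l$.
\end{pf}

\section{Proof of Theorem \ref{thC}}

The first subsection relates the characteristic points of $Z$ to the singular fibres. The second deduces a Riccati system for $t$. In the third we use this system to construct operators that kill $\omega$, and in the fourth we reach a contradiction.

\subsection{A key proposition}

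\begin{lem}\label{growth}
The element $Z$ has linear growth, and the points of $\Gamma=\Gamma(Z)$ are small.
\end{lem}

\begin{pf}
If $\DD Z$ were finite-dimensional, Lemma \ref{manin} with $\xi=\partial_0$ would bound $r$.

For $m\geq1$ the sheaf $\cc{D}_m(\cc{L})\omega$ has rank two, since $\partial_0j\neq0$. By Lemma \ref{local} it is contained in $\ell\Lambda_0$ at good places, in $\ell\Lambda_m$ at multiplicative places, and in $\ell\varpi^{-10m}\Lambda_0$ at the $O(1)$ additive places. So its degree is at most $12mn+O(1)$. Lemma \ref{wronskian} gives
\[\chi\cdot(\dim\DD_mZ-2)+\deg\cc{D}_m(\cc{L})Z\leq12mn+O(1).\]
The second term on the left is at least $-O(1)$. Dividing by $n$, we get $\dim\DD_mZ\leq12m+2$. Lemma \ref{slope} now applies, and gives $(m^2/2-cm)N\leq12mn+O(1)$. As $m$ is arbitrary, $N=o(n)$.
\end{pf}

In the rest of this subsection and in the next one, we replace $\FF$ by the finite extension generated by the points of $\Gamma$. It is generated by small elements, so it is ramified at $o(n)$ places. The genus and, by \eqref{theta}, the degree of $\Theta$ are now only $o(n)$. The rest of Section 2 is unaffected, $\Gamma$ does not change, and $\KK$ is still stable under the $\partial_a$.

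A \emph{cusp} will mean a multiplicative place outside $S$ and $\Theta$. For $\alpha\in\Gamma$, let $\Sigma_\alpha$ be the set of cusps at which the reduction of $\alpha$ is the conormal. The \emph{weight} of $\alpha$ is $w_\alpha=\lim\#\Sigma_\alpha/n$. Two distinct small points have the same reduction at only $o(n)$ places. So the sets $\Sigma_\alpha$ are disjoint up to $o(n)$ elements.

\begin{lem}\label{vertical}
Let $\xi$ be a small derivation.
\begin{itemize}
\item[i)] If $\xi(t)\in\KK(t)$, then $\xi(t)$ is a polynomial in $t$ of degree at most two.
\item[ii)] If $\xi\neq0$, then $\xi(j)\neq0$.
\end{itemize}
\end{lem}

\begin{pf}
The derivation $\xi$ is a section of $\cc{T}(G)$ for an effective divisor $G$ of degree $o(n)$. Hence
\begin{equation}\label{poles}
\ord_v\xi(t)\geq2\min(0,\ord_vt)-\ord_vG,
\end{equation}
and $h(1:t^2:\xi(t))\leq2n+o(n)$. If $\xi(t)=U(t)/W(t)$ in lowest terms, this height is $n\max(\deg W+2,\deg U)+o(n)$ by Subsection \ref{heights} b). This proves i).

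Suppose that $\xi(j)=J^\xi(t)+J'(t)\xi(t)$ vanishes. By i), $\xi(t)=Q(t)$ with $\deg Q\leq2$, and then $J^\xi+J'Q=0$ in $\KK(T)$. The double poles of this expression give $\xi(b_i)=Q(b_i)$ for all $i$. So $\xi$ moves the $b_i$ by an infinitesimal M\"obius transformation and kills their cross-ratios. By Definition \ref{datum} i) it kills the $b_i$, whence $Q=0$. By Definition \ref{datum} ii), $\xi=0$.
\end{pf}

\begin{pro}\label{key}
The points $\alpha\in\Gamma$ of weight $w_\alpha\geq1$ span $\PP^{q-1}$.
\end{pro}

\begin{pf}
These points are small. So it suffices to find, for each small derivation $\xi\neq0$, a point with $\alpha(\xi)\neq0$ and $w_\alpha\geq1$. Let $p$ be the number of $\alpha\in\Gamma$ with $\alpha(\xi)\neq0$. We will prove that
\begin{equation}\label{weights}
\sum_{\alpha(\xi)\neq0}w_\alpha\geq\max(1,p),
\end{equation}
which is enough.

By the Nullstellensatz, $(\prod_{\alpha\in\Gamma}\mathfrak p_\alpha)^d\subset I(Z)$ for some $d\geq2$. Put $l=d\cdot\#\Gamma$ and define subspaces of $H$ by
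\[N_0=D_lZ,\qquad N_m=N_{m-1}+\xi N_{m-1}.\]
We estimate $\dim N_m$ in two ways.

\smallskip
\textbf{1) The lower bound.} By Lemmas \ref{manin} and \ref{vertical}, the sequence $N_m$ increases strictly until its dimension is at least $r$. Moreover $N_{m-1}\subset D_{l+m-1}Z$, and the image of $N_m$ in $(\FF[X]/I(Z))_{l+m}$ contains the products of $\xi^m$ with all forms of degree $l$. Forms of degree $l$ separate the points of $\Gamma$, so this image has dimension at least $p$. Hence, for every fixed $m$,
\[\dim N_m\geq m\max(1,p).\]

\textbf{2) The upper bound.} Let $G$ be as in \eqref{poles}, with local equation $\gamma$, and put $\tilde\xi=\ell(\gamma\xi)\ell^{-1}$ locally. The sheaves
\[\cc{N}_0=\cc{D}_l(\cc{L})Z,\qquad\cc{N}_m=\cc{N}_{m-1}+\tilde\xi\cc{N}_{m-1}\subset\cc{D}_{l+m}(\cc{L})Z\]
are well defined and have generic fibres $N_m$. The quotient $\cc{N}_m/\cc{N}_{m-1}$ is a quotient of $\cc{N}_0(-mG)$. So modulo torsion it has degree at least $-o(n)$, and the same bound holds for $\cc{N}_0$.

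Call a cusp outside $G$ \emph{transverse} if $\xi(\varpi)$ is a unit there. Let $\nu_1$ be the number of transverse cusps that belong to some $\Sigma_\alpha$, and $\nu_0$ the number of the other transverse cusps. A cusp in $\Sigma_\alpha$ is not transverse when $\alpha(\xi)=0$. So $\lim\nu_1/n$ is at most the left side of \eqref{weights}.

Let $\cc{U}_m$ be the image of $\cc{N}_m$ in $V$. By Lemma \ref{local} it lies in $\ell\Lambda_0$ at good places, in $\ell\Lambda_{l+m}$ at transverse cusps, and in $\ell\Lambda_l$ at the other cusps outside $G$. The remaining places are $o(n)$ in number and each contributes at most $20(l+m)$. Therefore
\begin{equation}\label{upper}
\deg\cc{U}_m\leq12ln+m(\nu_0+\nu_1)+o(n).
\end{equation}

We claim that, for every $i\geq1$, the sheaf $\cc{N}_i/\cc{N}_{i-1}$ has torsion at each cusp $v$ counted by $\nu_0$. For each $\alpha\in\Gamma$ choose a linear form over $\cc{O}_v$ that vanishes at $\alpha$ and whose reduction does not vanish at the conormal. Let $\sigma$ be the $d$-th power of their product, and let $P\in\cc{D}_l(\cc{L})_v$ have symbol $\sigma$.

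Since $\sigma\in I(Z)$, we have $PZ\in D_{l-1}Z$. So $\tilde\xi PZ\in N_0$ and $\tilde\xi^iPZ\in N_{i-1}$. The class of $\tilde\xi^iPZ$ in $\cc{N}_i/\cc{N}_{i-1}$ is therefore torsion. By Lemma \ref{local} ii), $\tilde\xi^iP\omega$ does not belong to $\ell\Lambda_{l+i-1}$, which contains the image of $\cc{N}_{i-1}$. So the class is non-zero, and the claim follows. Thus
\begin{equation}\label{lower}
\deg\cc{N}_m\geq m\nu_0-o(n).
\end{equation}

Lemma \ref{wronskian}, together with \eqref{upper} and \eqref{lower}, gives
\[n(\dim N_m-2)\leq12ln+m\nu_1+o(n).\]
Divide by $mn$, take the limit along the sequence, and let $m$ tend to infinity. Comparison with part 1) gives \eqref{weights}.
\end{pf}

\subsection{A Riccati system}

\begin{pro}\label{riccati}
There are polynomials $Q_a\in\KK[T]$ of degree at most two such that $\partial_at=Q_a(t)$ for $a=0,\dots,q-1$.
\end{pro}

\begin{pf}
By Proposition \ref{key} there are $q$ linearly independent points of $\Gamma$ of weight at least one. The dual basis consists of small derivations, and the $\partial_a$ are $\KK$-linear combinations of them. So it suffices to treat a small derivation $\xi$ vanishing at $q-1\geq7$ of these points.

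There are at least $7n-o(n)$ cusps at which $\xi$ is regular and $\xi(\varpi)\equiv0$. Each of them is a zero of one function $t-b_i$, and there $\xi(t)\equiv\xi(b_i)$. Discard the index $i$ that occurs least often. At least $\frac{77}{12}n-o(n)$ cusps remain.

Choose $U,W\in\KK[T]$, not both zero, with $\deg U\leq6$ and $\deg W\leq4$, such that $U(b_i)=W(b_i)\xi(b_i)$ for the eleven remaining indices. This is possible because there are twelve unknown coefficients. Necessarily $W\neq0$.

The function $W(t)\xi(t)-U(t)$ has at least $\frac{77}{12}n-o(n)$ zeros. By \eqref{poles} its height is at most $6n+o(n)$. Since $\frac{77}{12}>6$, it is zero. We conclude by Lemma \ref{vertical} i).
\end{pf}

For $i=1,\dots,12$ define the vector
\[\alpha_i=\big(Q_a(b_i)-\partial_ab_i\big)_{0\leq a<q}\in\KK^q.\]
Call the index $i$ \emph{simple} if $\alpha_i\neq0$ and no other non-zero $\alpha_{i'}$ is proportional to it.

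\begin{lem}\label{four}
There are four simple indices whose vectors $\alpha_i$ are linearly independent, define points of $\Gamma$, and have non-zero first coordinate.
\end{lem}

\begin{pf}
Let $\alpha\in\Gamma$ have weight at least one. For some $i$, at least $n/13$ of the cusps in $\Sigma_\alpha$ are zeros of $t-b_i$. We have
\[\partial_a(t-b_i)=\alpha_{i,a}+(t-b_i)L_a(t),\qquad L_a\in\KK[T].\]
After discarding $o(n)$ cusps, we may assume that all the non-zero small elements in this formula are units at the remaining ones.

If $\alpha_i$ were zero, $\partial_0(t-b_i)$ would be divisible by $t-b_i$ at these cusps. This is impossible because $\partial_0\varpi$ is a unit. So $\alpha_i\neq0$, and the formula shows that it reduces to the conormal. In particular $\alpha_{i,0}\neq0$. The small points $\alpha$ and $[\alpha_i]$ have the same reduction at $n/13-o(n)$ places, so they are equal.

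Apply this to $q$ independent points of weight at least one. The sets of indices that define these points are non-empty and disjoint. At most $12-q$ of them have more than one element. This leaves at least $2q-12\geq4$ simple indices.
\end{pf}

\subsection{Construction of operators}

We now return to the original field $\FF$, for which $\deg\Theta=O(1)$. The polynomials $Q_a$ are unique, since $t$ is transcendental over the small elements. Taking traces in $\partial_at=Q_a(t)$ shows that their coefficients belong to $\FF$.

Let $e$ be one plus the largest height of these coefficients, so that $e=o(n)$. The elements of $\FF$ of height $O(e)$ form a subfield $\KK_e\subset\KK$, stable under the $\partial_a$. It contains the $b_i$ and the coefficients of $A$, $B$ and the $Q_a$.

\begin{lem}\label{annihilator}
Let $i$ be a simple index. There are $P_0,P_1\in\KK_e[\partial_0,\dots,\partial_{q-1}]$ such that the operator $P=P_0+P_1\circ t$ kills $\omega$ and its symbol does not vanish at $\alpha_i$.
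\end{lem}

\begin{pf}
We work on the projective line with function field $\KK_e(t)$. The $\partial_a$ preserve all its local rings, including the one at infinity, because $\deg Q_a\leq2$. The curve $E$ has multiplicative reduction at the twelve points $b_{i'}$ and good reduction elsewhere. Both $\omega$ and $t\omega$ belong to the lattice $\Lambda_0$ at every point.

Let $W_m\subset H^1_{dR}(E/\KK_e(t))$ be the space of classes that lie in $\Lambda_m$ at the points $b_{i'}$ with $\alpha_{i'}\neq0$, and in $\Lambda_0$ at all other points. It has finite dimension over $\KK_e$. The value of $\partial_a(t-b_{i'})$ at $b_{i'}$ is $\alpha_{i',a}$. So Lemma \ref{local} shows that $\partial_aW_m\subset W_{m+1}$. It also gives an injection of graded $\KK_e[X]$-modules
\[\bigoplus_{m\geq1}W_m/W_{m-1}\hookrightarrow\bigoplus_{\alpha_{i'}\neq0}\KK_e[X]/\mathfrak p_{\alpha_{i'}}.\]

Let $M$ be the $\KK_e[\partial]$-module generated by $\omega$ and $t\omega$. The $W_m$ induce a good filtration on $M$. Its graded module has dimension at most one and, as $i$ is simple, multiplicity at most one along $\mathfrak p_{\alpha_i}$. This multiplicity does not depend on the good filtration \cite[Appendix D.3]{HTT}.

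Now filter $M$ as a quotient of $\KK_e[\partial]^2$. The graded module is the quotient of $\KK_e[X]^2$ by the principal symbols $(\sigma_0,\sigma_1)$ of the relations $P_0\omega+P_1(t\omega)=0$. If all of them vanished at $\alpha_i$, the multiplicity would be at least two. So for some relation $(\sigma_0(\alpha_i),\sigma_1(\alpha_i))\neq(0,0)$. As $t\notin\KK_e$, the symbol $\sigma_0+t\sigma_1$ of $P$ does not vanish at $\alpha_i$.
\end{pf}

\subsection{Proof of Theorem \ref{thC}}

Renumber so that the indices given by Lemma \ref{four} are $1,2,3,4$. Let $i$ be one of them, take $P$ as in Lemma \ref{annihilator}, and put $\varphi=PZ\in F^r$.

If an operator $P'$ kills $\varphi$, then the symbol of $P'P$ belongs to $I(Z)$ and so vanishes at $\alpha_i$. Hence the symbol of $P'$ vanishes there, and $[\alpha_i]\in\Gamma(\varphi)$. In particular $\DD\varphi$ is infinite-dimensional. Since $\varphi\in\DD Z$, Lemma \ref{growth} shows that $\varphi$ has linear growth.

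By \eqref{ell}, the poles of $\ell$ and of $t\ell$ are bounded by $S$. The coefficients of $P_0$ and $P_1$ have height $O(e)$. So there is an effective divisor $G$ of degree $O(e)$, with local equations $\gamma$, such that
\[\gamma P\circ\ell=\gamma(P_0\circ\ell+P_1\circ t\ell)\]
is everywhere a local section of $\cc{D}_{m_0}$, where $m_0$ bounds the orders of $P_0$ and $P_1$. Applying Lemma \ref{wronskian} to $\ell\gamma P$, we obtain
\begin{equation}\label{phi}
\varphi\in H^0(C,\cc{O}_C(G))^{\oplus r}.
\end{equation}
There are two cases.

\smallskip
\textbf{a) $e$ is bounded.} By \eqref{phi} the coordinates of $\varphi$ span a $k$-vector space of bounded dimension. As $\partial_0$ is $k$-linear, a non-zero operator of bounded order in $F[\partial_0]$ kills $\varphi$. So $X_0$ vanishes on $\Gamma(\varphi)$. This contradicts $\alpha_{i,0}\neq0$.

\smallskip
\textbf{b) $e$ tends to infinity.} By \eqref{phi}, $\cc{D}_m(\cc{O}_C(G))\varphi$ is a subsheaf of $\cc{O}_C(G)^{\oplus r}$. Its degree is thus at most $\dim(\DD_m\varphi)\cdot\deg G\leq c'me$ for $m\geq1$. Let $N$ be the largest height of a point of $\Gamma(\varphi)$. Lemma \ref{slope} gives
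\[(m^2/2-cm)N\leq c'me+O(1).\]
As $m$ is arbitrary, $N=o(e)$.

Hence, for $i=1,\dots,4$, we can write $\alpha_i=\lambda_i\beta_i$, where $\lambda_i\in\FF$ and the coordinates of the vector $\beta_i$ have height $o(e)$. Put $\gamma_i=\prod(b_i-b_{i'})^{-1}$, the product being over the other three indices. We have $\sum_{i=1}^4\gamma_iQ(b_i)=0$ for every polynomial $Q$ of degree at most two. Therefore
\[\sum_{i=1}^4\gamma_i\lambda_i\beta_i=-\sum_{i=1}^4\gamma_i\,(\partial_ab_i)_{0\leq a<q}.\]
The $\gamma_i$ and the right side have bounded height, and the $\beta_i$ are linearly independent. By Cramer's rule the $\lambda_i$ have height $o(e)$. So the values $Q_a(b_i)=\lambda_i\beta_{i,a}+\partial_ab_i$ have height $o(e)$. By Lagrange interpolation, so do the coefficients of the $Q_a$. This contradicts the definition of $e$. \qed

\section{Proof of Theorems \ref{thA} and \ref{thB}}

\subsection{Proof of Theorem \ref{thA}}

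By Lemma \ref{normal} we may take $A$ and $B$ with coefficients in $k=\overline R$. Choose a maximal independent set of sections of $\cc{E}_C$. The covering, the minimal model of $\cc{E}_C$, the components of its reducible fibres and these sections spread out over an irreducible $k$-variety.

The height pairing is determined by intersection numbers \cite{Sh}. So on a dense open subset of this variety the pairing is constant, as are the genus and the degree of the covering. Specializing at a $k$-point, we may assume that everything is defined over $k$.

Let $t\in F=k(C)$ be the function given by the covering. We obtain a datum of size $g$, with $q=\mu(\cc{E})+1\in\{8,9\}$, and Theorem \ref{thC} applies. \qed

\medskip
Corollary \ref{corA} follows on applying the theorem to the generic member of the family.

\subsection{Fibres with algebraic invariant}

\begin{lem}\label{algebraic}
Let $K_0$ be a finitely generated field containing the coefficients of $A$ and $B$, and suppose that $\mu(\cc{E})=8$. There are only finitely many $t\in K_0$ with $J(t)\in\qq$.
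\end{lem}

\begin{pf}
The ramification divisor of $J$ has degree 22. The fibres above $0$ and $1728$ contribute at least 8 and 6, so there are at most eight other critical values. By Riemann's existence theorem, $R$ is algebraic over the field that they generate. Hence there are exactly eight of them, and they are transcendental. Moreover, all ramification indices above $0$ are equal to 3 and all those above $1728$ are equal to 2.

We claim that $\qq(J)$ is algebraically closed in $(K_0\qq)(T)$. Its algebraic closure there has genus zero, so it is of the form $\qq(J_1)$ with $J=\rho(J_1)$ and $\rho\in\qq(T)$. The critical values of $\rho$ are algebraic and are critical values of $J$, so they belong to $\{0,1728\}$. Then $\rho$ is totally ramified above both points. Its degree divides 3 and 2, which proves the claim.

So $J$, viewed as a rational function on a $\qq$-variety with function field $(K_0\qq)(T)$, has geometrically irreducible generic fibre. For all but finitely many $\lambda\in\qq$, the polynomial $6912A^3-\lambda\Delta$ is therefore irreducible of degree twelve over $K_0\qq$ and has no root in $K_0$. Each remaining $\lambda$ gives at most twelve values of $t$.
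\end{pf}

\subsection{Proof of Theorem \ref{thB}}

We may replace $K$ by a finite extension and disregard finitely many fibres. So we assume that the equation is as in Lemma \ref{normal}, that $b_i\in K$, and that $t\in K$. Let $K_0$ be the algebraic closure of $R$ in $K$. Let $Y$ be a smooth projective variety over $\overline R$ with function field $K\overline R$, and fix a projective embedding of $Y$.

\smallskip
\textbf{a) The case $t\notin K_0$.} Here $t$ is a non-constant function on $Y$. Let $C$ be the generic linear section of $Y$ of dimension one. We regard it over the algebraic closure $k'$ of the field generated over $\overline R$ by the coefficients of the linear forms. It is a smooth connected curve whose genus $g$ does not depend on $t$. We have $K\subset k'(C)$, and $t$ is not constant on $C$. Embedding $k'$ in $\CC$, we get $r_t\leq c(g)$ from Theorem \ref{thA}.

\smallskip
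\textbf{b) The case $t\in K_0$.} The group $E_t(K)/E_t(K_0)$ embeds in $\mathrm{Hom}(\mathrm{Alb}\,Y,E_t)$, which has rank at most $2\dim\mathrm{Alb}\,Y$. So it suffices to bound the rank of $E_t(K_0)$. By Lemma \ref{algebraic} we may assume that $J(t)$ is transcendental.

Let $u_1,\dots,u_8$ be a transcendence basis of $R$. Let $k_a\subset\overline R$ be the algebraic closure of the field generated by the $u_b$ with $b\neq a$. The intersection of the eight fields $k_a$ is $\qq$, so $J(t)\notin k_a$ for some $a$.

The field $F_a=K_0k_a$ is the function field of a curve over $k_a$, and it is algebraic over $R$. Thus $(k_a,F_a,A,B,t)$ is a datum with $q=8$, and its size does not depend on $t$. Theorem \ref{thC} bounds the rank of $E_t(F_a)$, and hence that of $E_t(K_0)$. \qed

\begin{thebibliography}{HTT}

\bibitem[Ab]{Ab} \emph{Mordell--Weil groups over unramified abelian extensions of function fields}, preprint, arXiv:2612.22835.

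\bibitem[DS]{DS} R. Dias Costa and C. Salgado, \emph{Large rank jumps on elliptic surfaces and the Hilbert property}, arXiv:2205.07801.

\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem[LS]{LS} D. Loughran and C. Salgado, \emph{Rank jumps on elliptic surfaces and the Hilbert property}, Ann. Inst. Fourier 72 (2022), 617--638.

\bibitem[M]{M} Yu. I. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963), 1395--1440.

\bibitem[N]{N} A. N\'eron, \emph{Propri\'et\'es arithm\'etiques de certaines familles de courbes alg\'ebriques}, Proc. Int. Congress Math. (Amsterdam, 1954), vol. III, 481--488.

\bibitem[P]{P} A. P\'al, \emph{Hodge theory and the Mordell--Weil rank of elliptic curves over extensions of function fields}, arXiv:1212.0965.

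\bibitem[R76]{R76} \emph{An elliptic curve over $\CC(t)$ of Mordell--Weil rank 76}, preprint, arXiv:2612.49086.

\bibitem[RR]{RR} A. Robinson and P. Roquette, \emph{On the finiteness theorem of Siegel and Mahler concerning Diophantine equations}, J. Number Theory 7 (1975), 121--176.

\bibitem[Sa]{Sa} C. Salgado, \emph{On the rank of the fibres of rational elliptic surfaces}, Algebra Number Theory 6 (2012); arXiv:1307.5912.

\bibitem[Sh]{Sh} T. Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990), 211--240.

\bibitem[U1]{U1} D. Ulmer, \emph{Elliptic curves with large rank over function fields}, Ann. of Math. 155 (2002), 295--315.

\bibitem[U2]{U2} D. Ulmer, \emph{Rational curves on elliptic surfaces}, J. Algebraic Geom. 26 (2017), 357--377.

\bibitem[V]{V} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213.

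\end{thebibliography}

\end{document}
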